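\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\L}{\mathcal{L}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}

\title{\bf Three-manifold groups and obstructed\\ simply connected Calabi--Yau threefolds}
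\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Bogomolov--Tian--Todorov theorem fails for simply connected
Calabi--Yau threefolds which are not K\"ahler. Up to a smooth factor, the germ
of the $\PSL_2(\C)$-representation space of any closed oriented
three-manifold at any unitary representation is the Kuranishi space of such a
threefold. From this we deduce that the Milnor algebra of every isolated
hypersurface singularity over $\Q$ occurs.
\end{abstract}

\section{Introduction}

Let $Y$ be a compact connected complex manifold of dimension three. We call
$Y$ a {\it Calabi--Yau threefold} if it is simply connected, its canonical
bundle is holomorphically trivial, and
$$
\H^i(Y,\O_Y)=\H^0(Y,\Omega^i_Y)=0\qquad(i=1,2).
$$
No K\"ahler metric is required. Non-K\"ahler examples arise even if one
starts from algebraic varieties. Clemens and Friedman obtained them by
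contracting rational curves and smoothing the resulting nodes (cf.\
\cite{Fri}), and Reid \cite{Rei} proposed to connect the moduli spaces of
projective Calabi--Yau threefolds through them. Hashimoto--Sano \cite{H-S}
obtained further examples by smoothing normal crossing varieties, following
the method of Kawamata--Namikawa \cite{K-N}.

The local moduli of $Y$ are described by its Kuranishi space $\Def(Y)$. We
study two questions about this germ.

The {\it unobstructedness problem} asks whether $\Def(Y)$ is smooth. For
K\"ahler $Y$ it is, by the theorem of Bogomolov, Tian and Todorov
(\cite{Bog}, \cite{Tia}, \cite{Tod}). The proofs of Kawamata \cite{Kaw} and
Ran \cite{Ran} rest only on the degeneration of the Hodge spectral sequence,
and the examples of \cite{Fri} and \cite{H-S} are unobstructed for this reason.
On the other hand, Nakamura \cite{Nak}, Ghys \cite{Ghy} and Rollenske
\cite{Rol} found obstructed manifolds with trivial canonical bundle. These are
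quotients of complex Lie groups, and their fundamental groups are infinite.
To our knowledge, no obstructed Calabi--Yau threefold in the above sense has
been known.

The {\it realization problem} asks which singularities $\Def(Y)$ can have.
Following Vakil \cite{Vak}, we disregard smooth factors: two analytic germs
are {\it stably isomorphic} if they become isomorphic after each is multiplied
by a smooth germ.

Our first result answers the unobstructedness problem in the negative.

\vspace{3mm}\noindent
{\bf Theorem} ({\it Theorem \ref{main1}}) {\it Let $M$ be a closed connected
oriented three-manifold and $\rho\colon\pi_1(M)\to\SO(3)\subset\PSL_2(\C)$ a
homomorphism. Then there is a Calabi--Yau threefold $Y$ such that $\Def(Y)$ is
stably isomorphic to the germ of the scheme $\Hom(\pi_1(M),\PSL_2(\C))$ at
$\rho$.}

\vspace{3mm}
The three-torus already gives a Kuranishi space which is not a complete
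intersection (Example \ref{torus}). For the realization problem, we write
$$
\Crit(f)=\Spec\C[[x_1,\ldots,x_q]]/(\partial f/\partial x_1,\ldots,
\partial f/\partial x_q).
$$
By a suitable choice of $M$, we obtain the following.

\vspace{3mm}\noindent
{\bf Theorem} ({\it Theorem \ref{main2}}) {\it Let $f\in\Q[x_1,\ldots,x_q]$
have an isolated critical point at the origin. Then there is a Calabi--Yau
threefold $Y$ such that $\Def(Y)$ is stably isomorphic to $\Crit(f)$.}

\vspace{3mm}
Thus $\Def(Y)$ can be nowhere reduced, with any multiplicity, and the first
obstruction can appear at an arbitrarily high order.

Our threefolds are crepant resolutions of quotients of $\PSL_2(\C)$ by a
lattice which acts on both sides. Ghys \cite{Ghy} introduced such actions, and
showed that they account for the deformations of $\SL_2(\C)/\Gamma$.
Fine--Panov \cite{F-P} found that actions with fixed points lead to simply
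connected threefolds with trivial canonical bundle; they start from orbifolds
singular along a knot, and resolve elliptic curves of singularities. We use
orbifolds singular along a graph. This makes the singular curves rational, so
that the resolution does not change the deformation functor. The graphs
resemble the webs of Kronheimer--Mrowka \cite{K-Mr}. A universality theorem
for representation spaces of closed three-manifolds is due to
Kapovich--Millson \cite{K-Mi}. We need oriented manifolds, and construct them
by a different method.

We collect some infinitesimal lemmas in \S 2. The threefolds are constructed,
and their Kuranishi spaces computed, in \S 3. In \S 4 we produce the necessary
lattices and prove the first theorem. The second theorem is proved in \S 5.

{\sc Conventions}: We put $G=\PSL_2(\C)$ and $K=\mathrm{PSU}(2)=\SO(3)$, and
$\g$ is the Lie algebra of $G$. The letter $A$ denotes an Artinian local
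$\C$-algebra with residue field $\C$ and maximal ideal $\m_A$. The kernel
$\widehat G(A)=\exp(\g\otimes\m_A)$ of $G(A)\to G(\C)$ is torsion free. We
identify an analytic germ with its functor of $A$-valued points. This loses
nothing, since formally isomorphic germs are isomorphic \cite{Art}. In
particular, the source and the target of a smooth morphism of such functors
are stably isomorphic. A {\it four-group} is a group isomorphic to $(\Z/2)^2$.

\section{Infinitesimal deformations}

\begin{dfn}
Let $\Gamma$ be a finitely generated group and $\rho\colon\Gamma\to G$ a
homomorphism. We denote by $R(\Gamma,\rho)$, or by $R(\Gamma)$, the germ of
the scheme $\Hom(\Gamma,G)$ at $\rho$. Its $A$-valued points are the
homomorphisms $r\colon\Gamma\to G(A)$ lifting $\rho$.
\end{dfn}

\begin{lem}\label{finite}
If $\Gamma$ is finite, every lift of $\rho$ is conjugate to $\rho$ under
$\widehat G(A)$, and $R(\Gamma)\to R(\Gamma')$ is smooth for every subgroup
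$\Gamma'$.
\end{lem}

\begin{proof}
Both assertions follow, by induction on the length of $A$, from
$\H^1(\Gamma,\g)=\H^1(\Gamma',\g)=0$.
\end{proof}

The involutions of $G$ form a single conjugacy class, which we denote by $I$.

\begin{lem}\label{three}
Every element of $K$ is a product $a_1a_2a_3$ of involutions of $K$ with
$a_1\ne a_2$. At such a triple, the multiplication $I^3\to G$ is a submersion.
An element of $\widehat G(A)$ which commutes with some lifts of $a_1$ and
$a_2$ is trivial.
\end{lem}

\begin{proof}
Given $k\in K$, take an involution $a_3\neq k$. The non-trivial rotation
$ka_3$ is a product of two distinct half-turns $a_1,a_2$. Their axes differ,
so they have no common non-zero fixed vector in $\g$. This gives the last
assertion by induction on the length of $A$. The image of the differential of
the multiplication contains
$$
(1-\Ad a_1)\g+\Ad a_1(1-\Ad a_2)\g .
$$
A vector orthogonal to this subspace for the Killing form is fixed by $a_1$
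and $a_2$, and hence is zero.
\end{proof}

\begin{lem}\label{tor}
Let $T\subset G$ be a maximal torus, $\n\subset\g$ the sum of its root spaces,
and $s_0\in T$ an element of order three.
\begin{enumerate}
\item Every lift of $s_0$ to $G(A)$ is uniquely of the form $e^\xi se^{-\xi}$,
where $\xi\in\n\otimes\m_A$ and $s\in T(A)$ lifts $s_0$.
\item Let $s\in T(A)$ lift $s_0$. If $g\in G(A)$ reduces to an element of $T$
and $gsg^{-1}\in T(A)$, then $g\in T(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
As $1-\Ad s_0$ is invertible on $\n$, the map
$(\xi,s)\mapsto e^\xi se^{-\xi}$ from $\n\times T$ to $G$ is a local
isomorphism at $(0,s_0)$. This is 1. For 2, write $g=e^\xi t$ with
$t\in T(A)$, and apply the uniqueness in 1.
\end{proof}

Suppose a group $\Gamma$ acts on a space $S$, and let $\L$ be an equivariant
sheaf of complex Lie algebras on $S$. Let $D_{\L}(A)$ be the set of isomorphism
classes of equivariant torsors under $\exp(\L\otimes\m_A)$. We write
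$\H^i(\L)$ for the equivariant cohomology. Both are functorial for pull-backs
and for homomorphisms of sheaves of Lie algebras. The following comparison
principle is standard (cf.\ \cite{G-M}).

\begin{lem}\label{compare}
Suppose $\H^0(\L)=\H^0(\L')=0$. A morphism from $\L$ to $\L'$ as above which is
bijective on $\H^1$ and injective on $\H^2$ induces an isomorphism
$D_{\L}\to D_{\L'}$.
\end{lem}

\begin{proof}
A small extension $A'\to A$ with kernel $J$ gives a central extension of
$\exp(\L\otimes\m_A)$ by $\L\otimes J$. A torsor over $A$ lifts if and only if
its obstruction in $\H^2(\L)\otimes J$ vanishes. Since $\H^0(\L)=0$, torsors
have no non-trivial automorphisms, so the classes of lifts then form a
principal homogeneous space under $\H^1(\L)\otimes J$. All this is functorial,
and we conclude by induction on the length.
\end{proof}

Two cases matter to us. For the tangent sheaf $\Theta_Y$ of a compact complex
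manifold with $\H^0(Y,\Theta_Y)=0$, and the trivial group, we have
$D_{\Theta_Y}=\Def(Y)$. For $S$ a point and $\Gamma$ acting on $\g$ by
$\Ad\rho$, we have $D_{\g}=R(\Gamma,\rho)/\widehat G$, and the projection
$R(\Gamma,\rho)\to D_{\g}$ is smooth.

\section{Twisted quotients of $\PSL_2(\C)$}

Let $\Gamma\subset G$ be a cocompact lattice, possibly with torsion, and let
$\rho\colon\Gamma\to K$ be a homomorphism. We let $\Gamma$ act on $G$ by
\begin{equation}\label{action}
\gamma\cdot g=\gamma\,g\,\rho(\gamma)^{-1}.
\end{equation}
This action covers the usual one on the hyperbolic space $G/K$, so it is proper
and cocompact. It preserves a bi-invariant holomorphic volume form. Let
$p\colon G\to X$ be the quotient. The stabilizer of $g$ is the finite group
$$
\Gamma_g=\{\gamma\in\Gamma\mid g^{-1}\gamma g=\rho(\gamma)\}.
$$
We call an involution $\gamma\in\Gamma$ {\it essential} if $\rho(\gamma)\ne1$.
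These are exactly the involutions having a fixed point in $G$.

\begin{dfn}\label{adm}
The pair $(\Gamma,\rho)$ is {\it admissible} if the following hold:
\begin{description}
\item[{\rm (a)}] Each $\Gamma_g$ has order at most two or is a four-group.
\item[{\rm (b)}] The essential involutions generate $\Gamma$.
\item[{\rm (c)}] Each essential involution lies in a four-group of $\Gamma$
on which $\rho$ is injective.
\end{description}
\end{dfn}

We fix an admissible pair until the end of this section. By (b) and (c), the
group $\rho(\Gamma)$ contains a four-group, and hence
\begin{equation}\label{noinv}
\H^0(\Gamma,\g)=0 .
\end{equation}
Let $\pi\colon Y\to X$ be the blow-up of the reduced singular locus of $X$.

\begin{thm}\label{geom}
The space $Y$ is a Calabi--Yau threefold, and $\Def(Y)$ is stably isomorphic
to $R(\Gamma,\rho)$.
\end{thm}

The proof occupies the remainder of the section. We begin with the local
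structure of $\pi$. The group $\Gamma_g$ acts on the tangent space at $g$
through the adjoint representation. By (a), therefore, $X$ is locally
isomorphic to the quotient of $\C^3$ by the group of diagonal sign changes of
determinant one, that is, to
$$
U=\{(x,y,z,w)\in\C^4\mid w^2=xyz\}.
$$
The reduced singular locus of $U$ has the ideal $(xy,yz,zx,w)$. Its blow-up
$\widetilde U$ is a toric variety covered by four copies of $\C^3$. One has
the coordinates $(xy/w,\,yz/w,\,zx/w)$. Another has the coordinates $(x,y,t)$,
where $w=xyt$ and $z=xyt^2$, and the last two are obtained by permuting
$x,y,z$. In each chart $dx\wedge dy\wedge dz/w$ is a non-zero constant
multiple of the coordinate volume form. Hence $Y$ is smooth and its canonical
bundle is trivial. The exceptional divisor $E$ has normal crossings, and
$R^i\pi_*\O_Y=0$ for $i>0$.

Let $\Theta_X$ be the sheaf of derivations of $\O_X$. Local flows on $X$
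preserve the singular locus, and so lift to $Y$. Also, the action
(\ref{action}) is free in codimension one. Thus
\begin{equation}\label{theta}
\pi_*\Theta_Y=\Theta_X=(p_*\Theta_G)^\Gamma .
\end{equation}

\begin{lem}\label{rational}
Let $C$ be the normalization of the singular locus of $X$. Then
$\H^0(C,\Omega^1_C)=0$.
\end{lem}

\begin{proof}
A component of $C$ is dominated by a component $F$ of the fixed locus of an
essential involution $\gamma$. The centralizer $Z$ of $\gamma$ in $G$ has two
components. Its identity component $T$ is isomorphic to $\C^\times$, and
$Z\setminus T$ acts on $T$ by inversion. For $g\in F$, the fixed locus is $Zg$,
and $F=Tg$.

By (c), there is $\delta$ such that $\langle\gamma,\delta\rangle$ is a
four-group on which $\rho$ is injective. Both $\delta$ and
$\delta'=g\rho(\delta)g^{-1}$ are involutions of $Z$ different from $\gamma$,
so both lie in $Z\setminus T$. For $t\in T$ we get
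$$
\delta\cdot(tg)=\delta t\delta'g=t^{-1}(\delta\delta')g,\qquad
\delta\delta'\in T.
$$
Thus $\delta$ preserves $F$ and changes the sign of $dt/t$.

The translates of $F$ form a locally finite family, so the stabilizer of $F$
acts properly and cocompactly on $F\cong\C^\times$. Its subgroup acting by
multiplications has finite index, and the quotient by this subgroup is an
elliptic curve. Hence the pull-back to $F$ of a holomorphic $1$-form on $C$ is
a constant multiple of $dt/t$. Being invariant under $\delta$, it is zero.
\end{proof}

\begin{lem}\label{direct}
We have $\H^0(X,R^1\pi_*\Theta_Y)=0$.
\end{lem}

\begin{proof}
We first show that $R^1\pi_*\Theta_Y(-\log E)=0$. This can be checked on
$\widetilde U$. Its toric boundary is $E+B_1+B_2+B_3$, where $B_1$ is the
divisor $t=0$ in the chart $(x,y,t)$, and $B_2$, $B_3$ are defined similarly.
Each $B_j$ lies in a single chart, and so is affine. The logarithmic tangent
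bundle of the whole boundary is trivial, whence an exact sequence
$$
0\longrightarrow\O_{\widetilde U}^{\oplus3}\longrightarrow
\Theta_{\widetilde U}(-\log E)\longrightarrow
\bigoplus_{j=1}^3\O_{B_j}(B_j)\longrightarrow0 .
$$
The outer terms have no $\H^1$, which proves the claim.

Let $\nu\colon\widetilde E\to Y$ be the normalization of $E$. Its normal
bundle is $\Omega^2_{\widetilde E}$ by adjunction, so we have
$$
0\longrightarrow\Theta_Y(-\log E)\longrightarrow\Theta_Y\longrightarrow
\nu_*\Omega^2_{\widetilde E}\longrightarrow0 .
$$
The morphism $h\colon\widetilde E\to C$ from a smooth surface to a smooth curve
is proper with connected fibers. Hence
$R^1h_*\Omega^2_{\widetilde E}=\Omega^1_C$ by duality. It follows that
$R^1\pi_*\Theta_Y$ injects into the direct image of $\Omega^1_C$, and Lemma
\ref{rational} applies.
\end{proof}

The next lemma is a version, twisted by $\rho$, of the computation underlying
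\cite{Ghy}.

\begin{lem}\label{coh}
Let $V$ be a finite dimensional unitary representation of $\Gamma$, and let
$\Gamma$ act on $\O(G)$ through {\rm (\ref{action})}. Then the map
$$
\H^i(\Gamma,V)\longrightarrow\H^i(\Gamma,\O(G)\otimes V)
=\H^i\bigl(X,(p_*\O_G\otimes V)^\Gamma\bigr)
$$
is injective for all $i$ and bijective for $i=0,1$.
\end{lem}

\begin{proof}
The equality holds because $G$ is Stein and the stabilizers are finite. In
particular, these spaces are finite dimensional.

Let $W$ be a non-trivial irreducible holomorphic representation of $G$, and
$V'$ any finite dimensional unitary representation of $\Gamma$. We recall that
\begin{equation}\label{vanish}
\H^i(\Gamma,W\otimes V')=0\qquad\mbox{for all }i.
\end{equation}
Indeed, we may pass to a torsion free subgroup of finite index. By Matsushima's
formula \cite[Ch.\ VII]{B-W}, the group in (\ref{vanish}) is then a sum of
relative Lie algebra cohomology groups of modules $\Pi\otimes W$, with $\Pi$
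irreducible and unitary. By Wigner's lemma \cite[Ch.\ I]{B-W}, such a summand
vanishes unless $\Pi$ and $W^*$ have the same infinitesimal character. The
holomorphic and the antiholomorphic Casimir operators act on $\Pi$ by complex
conjugate scalars. On $W^*$ the first is non-zero and the second is zero. This
proves (\ref{vanish}).

For a continuous class function $\chi$ on $K$, put
$(P_\chi\varphi)(g)=\int_K\varphi(gk)\chi(k)\,dk$. This is a continuous
$\Gamma$-equivariant operator on the Fr\'echet space $\O(G)$. The operator
$P_1$ is a projection onto the constants, which gives the injectivity. If
$\chi$ is a non-trivial irreducible character, the image of $P_\chi$ is a space
$W\otimes W^*$ of matrix coefficients. Here $\Gamma$ acts on $W$ through its
inclusion in $G$, and on $W^*$ unitarily through $\rho$. So (\ref{vanish})
applies to its tensor product with $V$.

Choose finite linear combinations $\chi_N$ of characters which form an
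approximate identity on $K$. Let $c$ be a cocycle of degree $0$ or $1$ with
$P_1c=0$. Each $P_{\chi_N}c$ is a coboundary by (\ref{vanish}), and
$P_{\chi_N}c\to c$. In degree zero this gives $c=0$. In degree one, the
coboundaries are the image of a continuous linear map of Fr\'echet spaces and
have finite codimension in the cocycles. They therefore form a closed
subspace, which contains $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
We first show that $Y$ is simply connected. Let $\widetilde\Gamma$ be the group
of all lifts to $\SL_2(\C)$ of the transformations (\ref{action}). The inverse
image of the smooth locus $X^\circ$ in $\SL_2(\C)$ is the complement of a
closed analytic curve, so $\pi_1(X^\circ)=\widetilde\Gamma$. This group
surjects onto $\pi_1(Y)$. Let $\gamma$ be an essential involution. Its two
lifts are $g\mapsto\pm agb^{-1}$, where $a$ and $b$ have trace zero. Since $a$
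is conjugate to both $b$ and $-b$, each lift fixes a curve. At a general point
of that curve, it generates the local fundamental group of a transversal
$A_1$-singularity, whose resolution is simply connected. So both lifts die in
$\pi_1(Y)$. By (b), these elements generate $\widetilde\Gamma$, and
$\pi_1(Y)=1$.

Lemma \ref{coh} and (b) give
$\H^1(Y,\O_Y)=\H^1(X,\O_X)=\H^1(\Gamma,\C)=0$. Serre duality gives
$\H^2(Y,\O_Y)=0$. The left invariant vector fields identify $\Theta_G$
equivariantly with $\O_G\otimes\g$, where $\Gamma$ acts on $\g$ by $\Ad\rho$.
The sheaves $\Omega^1_G$ and $\Omega^2_G$ are isomorphic to it. A holomorphic
$1$-form or $2$-form on $Y$ defines, by Hartogs' theorem, an invariant form on
$G$. It vanishes by Lemma \ref{coh} and (\ref{noinv}). Hence $Y$ is a
Calabi--Yau threefold.

By (\ref{theta}), we have morphisms of functors
$$
D_{\g}\longrightarrow D_{\Theta_G}\longleftarrow D_{\Theta_X}
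\longrightarrow D_{\Theta_Y},
$$
where the first two functors are taken $\Gamma$-equivariantly. All four sheaves
have $\H^0=0$. We check the other hypotheses of Lemma \ref{compare}. For the
first arrow they follow from Lemma \ref{coh}. The second induces isomorphisms
in all degrees, because the stabilizers are finite. For the third we use Lemma
\ref{direct} and the exact sequence
$$
0\to\H^1(\Theta_X)\to\H^1(\Theta_Y)\to\H^0(R^1\pi_*\Theta_Y)\to
\H^2(\Theta_X)\to\H^2(\Theta_Y).
$$
Thus $\Def(Y)\cong D_{\g}$, and $R(\Gamma,\rho)$ is smooth over $\Def(Y)$.
\end{proof}

\section{Admissible pairs and three-manifolds}

By a {\it weighted graph} we mean a finite graph $W\subset S^3$, whose
components are circles or trivalent graphs, with an integer $\geq2$ attached to
each edge or circle. We require the weights at each vertex to be of the form
$(2,2,k)$. It defines an oriented orbifold with underlying space $S^3$. The
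orbifold fundamental group $\Gamma(W)$ is the quotient of
$\pi_1(S^3\setminus W)$ by the relations $\mu^k=1$, where $\mu$ is a meridian of
an edge or circle of weight $k$. It is generated by meridians.

We call $W$ {\it hyperbolic} if this orbifold is hyperbolic. Then $\Gamma(W)$
is a cocompact lattice in $G$, and each finite subgroup is conjugate to a
subgroup of a local group. The local group of a vertex of type $(2,2,k)$ is
dihedral of order $2k$. It is generated by meridians of the two edges of weight
two, whose product is a meridian of the third edge.

This section is devoted to our first main result.

\begin{thm}\label{main1}
Let $M$ be a closed connected oriented three-manifold and
$\rho\colon\pi_1(M)\to K$ a homomorphism. Then there is a Calabi--Yau threefold
$Y$ such that $\Def(Y)$ is stably isomorphic to $R(\pi_1(M),\rho)$.
\end{thm}

We need a way of making a weighted graph hyperbolic. Following Myers
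\cite{Mye}, a compact connected orientable three-manifold is {\it excellent} if
it is irreducible and boundary-irreducible, is not a ball, contains a two-sided
proper incompressible surface, and every proper incompressible surface of Euler
characteristic zero in it is parallel to the boundary. We use the following
known results.

\begin{description}
\item[{\rm (i)}] (\cite[Theorem 1.1]{Mye}) Let $P$ be a compact connected
orientable three-manifold, and $J$ a non-empty compact proper one-dimensional
submanifold meeting each sphere of $\partial P$ in at least two points. Then
$J$ is homotopic, relative to $\partial J$, to a proper submanifold with
excellent exterior.
\item[{\rm (ii)}] (\cite[Lemma 2.1]{Mye}) Glue two excellent manifolds along
compact subsurfaces of their boundaries. Suppose that these subsurfaces and the
closures of their complements are incompressible, and that each component of
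the glued surface has negative Euler characteristic. Then the result is
excellent.
\item[{\rm (iii)}] (Thurston \cite{Thu}; see also \cite[Appendix B]{B-P}) If a
link in a closed orientable three-manifold has excellent exterior, then all
sufficiently large weights on its components define hyperbolic orbifolds.
\item[{\rm (iv)}] (\cite{BLP}, \cite{D-L}) A closed orientable three-orbifold
with a hyperbolic finite cover is hyperbolic.
\end{description}

Write $S^3$ as the union of two balls $B_+$ and $B_-$ with common boundary $S$.
A {\it theta graph} consists of two vertices joined by three edges.

\begin{lem}\label{hyp}
Let $\theta\subset S$ be a non-empty union of theta graphs lying in disjoint
discs. Let $L\subset B_+$ be a union of disjoint proper arcs whose end points
are interior points of edges of $\theta$. Then there is an arc $J\subset S^3$,
disjoint from $L$ and meeting $\theta$ exactly in its two end points, which are
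interior points of edges, with the following property. If $\theta$, $L$, $J$
are given the weights $2$, $n$, $m$, then $\theta\cup L\cup J$ is hyperbolic
for all sufficiently large $n$ and $m$.
\end{lem}

\begin{proof}
The graph $\theta$ divides $S$ into faces. Give the two discs enclosed by each
theta graph the colors $1$ and $2$, and the remaining face the color $3$.
Choose an arc $J$ with end points as stated, which leaves both end points into
$B_+$, is otherwise transverse to $S$, and crosses every face at least twice.
Apply (i) to $J\cap B_+$ in the exterior of $L$ in $B_+$, and to $J\cap B_-$ in
$B_-$. We may then assume that the manifolds $P_\pm$, obtained from $B_\pm$ by
removing an open regular neighborhood of $L\cup J$ in $S^3$, are excellent. The
boundary of $P_\pm$ consists of punctured faces and of tubes around arcs. In
addition, $\partial P_-$ contains a small hemisphere below each end point of
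$L\cup J$. The meridians of the tubes are non-zero in $\H_1(P_\pm,\Z)$.

For $\epsilon\in(\Z/2)^3$, let $B_\epsilon$ be a copy of $B_+$ or of $B_-$
according as the sum of the entries of $\epsilon$ is even or odd. For
$i=1,2,3$, glue $B_\epsilon$ to $B_{\epsilon+e_i}$ along the faces of color
$i$, where $e_i$ is the $i$-th basis vector. We obtain a closed oriented
manifold $M'$, which is a $(\Z/2)^2$-cover of $S^3$ branched to order two along
$\theta$. The inverse image $L'$ of $L\cup J$ is a link in $M'$. With the
weights $n$ and $m$, it defines a fourfold orbifold cover of the orbifold in
question. By (iii) and (iv), it suffices to show that the exterior of $L'$ is
excellent.

This exterior is assembled from eight copies of $P_\pm$ in three stages. At the
$i$-th stage, the pieces already obtained are glued in pairs along their
punctured faces of color $i$. We show by induction that the pieces are
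excellent, and that the copies of $P_\pm$ are $\pi_1$-injective in them. Let
$Q$ be a piece before the $i$-th stage, $F\subset\partial Q$ the union of its
punctured faces of color $i$, and $F'$ the closure of $\partial Q\setminus F$.

Every punctured face has negative Euler characteristic and contains a meridian.
A component of $F$ is obtained by gluing such faces along boundary arcs or
circles, so it has the same two properties. The surface $F'$ is a union of
tubes, hemispheres, and punctured faces of colors greater than $i$. A
hemisphere is adjacent to a face of some color $j\ne i$. If $j>i$, that face
lies in $F'$. If $j<i$, the hemisphere has already been joined to a tube. So
every component of $F'$ also contains a meridian.

By the induction hypothesis, meridians are non-trivial in $\pi_1(Q)$. Hence no
component of $F$ or $F'$ is a disc, and all curves of $\partial F$ are
essential in $\partial Q$. As $\partial Q$ is incompressible, so are $F$ and
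$F'$. Now (ii) shows that the new pieces are excellent. The old pieces are
$\pi_1$-injective in them, because $F$ is incompressible on both sides.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Theorem \ref{geom}, it is enough to find an admissible pair $(\Gamma,\rho)$
with a smooth morphism $R(\Gamma)\to R(\pi_1(M))$. We do this in four steps,
writing $\rho$ for each of the representations constructed. Let $n$ be a
multiple of four and $m$ an odd integer. The graphs below do not depend on $n$
and $m$, which will be taken large in Step 3.

{\sc Step 1}: By the Lickorish--Wallace theorem \cite{Lic}, $M$ is obtained by
surgery on a non-empty framed link in $S^3$. Let $\Pi$ be the group of this
link, and $\mu_i$, $\lambda_i$ the meridians and the framing longitudes. Then
$\pi_1(M)$ is the quotient of $\Pi$ by the relations $\lambda_i=1$. Replace
each component by three parallel copies, using its framing, and give all copies
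the weight $n$. Call the result $W_1$. By van Kampen's theorem, $\Gamma(W_1)$
is generated by $\Pi$ and meridians $a_{i1},a_{i2},a_{i3}$, subject to
$$
\mu_i=a_{i1}a_{i2}a_{i3},\qquad[\lambda_i,a_{ij}]=1,\qquad a_{ij}^n=1 .
$$
By Lemma \ref{three}, we can extend $\rho$ from $\Pi$ to a homomorphism
$\Gamma(W_1)\to K$ such that the $\rho(a_{ij})$ are involutions and
$\rho(a_{i1})\ne\rho(a_{i2})$.

Let $r$ be a lift of $\rho$ over $A$. Lemma \ref{finite}, applied to $\Z/n$,
shows that $r(a_{ij})\in I(A)$. Lemma \ref{three} shows that $r(\lambda_i)=1$.
So a point of $R(\Gamma(W_1))$ is the same thing as a point $r$ of
$R(\pi_1(M))$ together with, for each $i$, a lift to $I^3(A)$ of the chosen
triple whose product is $r(\mu_i)$. By Lemma \ref{three} again,
$R(\Gamma(W_1))\to R(\pi_1(M))$ is smooth.

{\sc Step 2}: Consider the edge graph of a tetrahedron, with weight $n$ on one
edge and weight two on the others. Its orbifold is the double of a spherical
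Coxeter tetrahedron. Hence its group $\Lambda$ is the even subgroup of the
finite Coxeter group
$$
\langle s_1,s_2\mid s_1^2,\,s_2^2,\,(s_1s_2)^n\rangle\times
\langle s_3,s_4\mid s_3^2,\,s_4^2,\,(s_3s_4)^2\rangle ,
$$
and the $s_is_j$ are meridians. The five edges of weight two form a theta
graph, two edges of which carry the end points of the sixth edge.

Take the connected sum of each component of $W_1$ with a copy of this graph,
along the edge of weight $n$. Call the result $W_2$. The group $\Gamma(W_2)$ is
obtained from $\Gamma(W_1)$ by adjoining a copy of $\Lambda$ for each
$a_{ij}$, with the relation $s_1s_2=a_{ij}$. Choose a four-group
$\{1,a,b,ab\}\subset K$ with $a=\rho(a_{ij})$, and send $s_1,s_2,s_3,s_4$ to
$1,a,b,ab$. This extends $\rho$ to $\Gamma(W_2)$, in such a way that every
meridian goes to an involution. The morphism
$R(\Gamma(W_2))\to R(\Gamma(W_1))$ is a base change of a product of morphisms
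$R(\Lambda)\to R(\Z/n)$. It is smooth by Lemma \ref{finite}.

{\sc Step 3}: Place $W_1$ in the interior of $B_+$. We may perform the
connected sums in disjoint small balls centered on $S$, each meeting $W_1$ in
an unknotted arc. Then $W_2$ takes the form $\theta\cup L$ of Lemma \ref{hyp}.
Let $W=W_2\cup J$ be the graph given by that lemma, and take $n$ and $m$ so
large that $W$ is hyperbolic. Put $\Gamma=\Gamma(W)$.

The quotient of $\Gamma$ by the normal closure of a meridian $\mu_J$ of $J$ is
$\Gamma(W_2)$. We pull $\rho$ back to $\Gamma$. For any lift $r$, the element
$r(\mu_J)$ of $\widehat G(A)$ has finite order, and so is trivial. Therefore
$R(\Gamma)=R(\Gamma(W_2))$.

{\sc Step 4}: It remains to verify the conditions of Definition \ref{adm}.

For $\gamma\in\Gamma_g$, the elements $\gamma$ and $\rho(\gamma)$ have the same
order. No non-trivial power of $\mu_J$ has this property. Neither has a
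non-trivial power of a meridian of $L$: even powers are killed by $\rho$, while
odd powers have order divisible by four and go to involutions. A subgroup of a
dihedral group which meets the cyclic subgroup of index two trivially has order
at most two. The remaining local groups have order two or are four-groups. This
proves (a).

Meridians of edges of weight two are essential involutions. Every other edge
ends at a vertex, so its meridian is a product of two of these. This proves
(b).

The involution in the local group of an edge of $L$ is an even power of the
meridian, and is not essential. Hence every essential involution is conjugate
to a meridian of an edge of weight two. At an end point of $J$, the meridians
of the two edges of weight two are conjugate, because $m$ is odd. Moreover,
each edge of weight two of the tetrahedron contains a vertex of type $(2,2,2)$.
So every essential involution is conjugate into the local group of such a
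vertex. This is a four-group whose three involutions are meridians of weight
two, and $\rho$ is injective on it. This proves (c).
\end{proof}

\section{Milnor algebras as Kuranishi spaces}

We now apply Theorem \ref{main1} to the realization problem.

\begin{thm}\label{main2}
Let $f\in\Q[x_1,\ldots,x_q]$ have an isolated critical point at the origin.
Then there is a Calabi--Yau threefold $Y$ such that $\Def(Y)$ is stably
isomorphic to $\Crit(f)$.
\end{thm}

We shall glue three-manifolds along tori. Products of planar surfaces with a
circle impose linear relations on the logarithms of eigenvalues, and the
figure-eight knot supplies a non-linear one. The function $\Psi$ below is an
analogue of the potential of Neumann--Zagier \cite{N-Z}.

Let $N$ be the bundle over the circle, with fiber a one-holed torus, such that
$$
\pi_1(N)=\langle a,b,t\mid tat^{-1}=ab,\ tbt^{-1}=bab\rangle .
$$
The monodromy fixes $\lambda=aba^{-1}b^{-1}$. Thus $N$ is orientable, and its
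boundary is a torus whose group has the basis $t,\lambda$. We use instead the
basis
$$
\alpha=t\lambda,\qquad\beta=t^2\lambda .
$$
Sending $a$, $b$, $t$ to the unit quaternions $\mathbf i$, $\mathbf j$,
$(1-\mathbf i-\mathbf j-\mathbf k)/2$ defines a representation in
$\mathrm{SU}(2)$, and hence $\rho_N\colon\pi_1(N)\to K$. Let $T\subset G$ be
the maximal torus containing $\rho_N(t)$. We identify $T$ with $\C^\times$ by
the ratio of eigenvalues. Then $\rho_N(t)$ is a primitive cube root of unity
$\zeta$ and $\rho_N(\lambda)=1$, so that $\rho_N(\alpha)=\zeta$ and
$\rho_N(\beta)=\zeta^2$. Let $R'_N$ be the functor of lifts $r$ of $\rho_N$
with $r(\alpha)\in T(A)$. For such a lift, write $r(\alpha)=\zeta e^{w}$ with
$w\in\m_A$.

\begin{lem}\label{block}
The morphism $w\colon R'_N\to(\C,0)$ is smooth. There is a power series
$$
\Psi(w)=\frac{w^2}{2}+c\,\frac{w^3}{3}+\cdots,\qquad c\ne0,
$$
such that $r(\beta)=\zeta^2e^{\Psi'(w)}\in T(A)$ for all $r\in R'_N(A)$.
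\end{lem}

\begin{proof}
Lifts in $G(A)$ correspond bijectively to lifts in $\SL_2(A)$, so we may use
traces. We refer to \cite{Gol} for the classical facts about them. Put
$x=\tr a$, $y=\tr b$ and $z=\tr ab$. The irreducible pairs $(a,b)$ form a
principal $G$-bundle over an open subset of the $(x,y,z)$-space. Hence a lift
of the pair $(a,b)$ extends to $\pi_1(N)$, necessarily uniquely, if and only if
$(ab,bab)$ has the same trace coordinates as $(a,b)$. These conditions read
$z=x$, $yz-x=y$ and $z(yz-x)-y=z$, that is,
$$
z=x,\qquad xy=x+y .
$$
So the lifts, up to conjugation by $\widehat G(A)$, are parametrized by
$x\in\m_A$. Put $s=xy=-x^2+\cdots$. We have
$$
\tr\lambda=x^2+y^2+z^2-xyz-2=s^2-3s-2 .
$$

Put $\tau=\tr t$. The relations give $bt=a^{-1}ta$, $ta=b^{-1}tb$ and
$abt=ta$, so that $\tr bt=\tr at=\tr abt=\tau$. Fricke's formulas for the sum
and the product of $\tr abt$ and $\tr bat$ then become
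\begin{align*}
\tau+\tr bat&=\tau(x+y+z-xy)=\tau x,\\
\tau\cdot\tr bat&=\tr\lambda-2+\tau^2(3+z-x-y).
\end{align*}
Eliminating $\tr bat$, we find $\tau^2(s-4)=(s-4)(s+1)$. Thus $\tau^2=1+s$.

By Lemma \ref{tor}, the morphism $x\colon R'_N\to(\C,0)$ is smooth, and two
points with the same $x$ are conjugate under $T(A)$. By the same lemma, $r(t)$
and $r(\lambda)$ lie in $T(A)$. So $r(t)=\zeta e^{u}$ and $r(\lambda)=e^{v}$,
where $u$ and $v$ are power series in $x$ without constant term. Squaring the
traces, we obtain
$$
\zeta e^u+\zeta^{-1}e^{-u}+2=1+s,\qquad
e^v+e^{-v}+2=(s^2-3s-2)^2=4+12s+\cdots .
$$
Therefore $u$ has order exactly two in $x$, and $v$ has order exactly one.
Hence $w=u+v$ is a coordinate. Finally $r(\beta)=\zeta^2e^{w+u}$, and we take
$\Psi'(w)=w+u$.
\end{proof}

We call a linear form $\ell=\sum a_ix_i$ {\it allowed} if $a_i\in\Z$ and
$\sum a_i\equiv1\pmod 3$.

\begin{lem}\label{graph}
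Let $\ell_1,\ldots,\ell_k$ $(k\geq1)$ be allowed forms in $x_1,\ldots,x_q$, and
$\sigma_1,\ldots,\sigma_k$ signs with $\sum\sigma_j\ell_j=0$. Put
$\Phi=\sum_j\sigma_j\Psi(\ell_j)$. Then there are a closed connected oriented
three-manifold $M$ and $\rho\colon\pi_1(M)\to K$ such that $R(\pi_1(M),\rho)$
is stably isomorphic to $\Crit(\Phi)$.
\end{lem}

\begin{proof}
Write $\ell_j=\sum_ia_{ij}x_i$. Form a bipartite graph with vertices
$i=1,\ldots,q$ and $j=1,\ldots,k$. Join each $i$ to each $j$ by a non-empty set
of edges $e$, carrying signs $\epsilon_e$ whose sum is $a_{ij}$.

To the vertex $i$ we attach the product of a circle $h_i$ with an oriented
compact planar surface having one boundary circle $c_e$ for each edge at $i$.
To the vertex $j$ we attach the product of a circle $h'_j$ with such a surface
having one boundary circle $d_e$ for each edge at $j$, and one further boundary
circle $d'_j$. In the groups of these pieces, $h_i$ and $h'_j$ are central, and
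$$
\prod_{e\ \mathrm{at}\ i}c_e=1,\qquad d'_j\prod_{e\ \mathrm{at}\ j}d_e=1 .
$$
For an edge $e$ from $i$ to $j$, glue the two corresponding tori by
$$
c_e=(h'_j)^{\epsilon_e},\qquad h_i=d_e^{\epsilon_e}.
$$
This identification reverses the boundary orientations. To the remaining torus
at $j$, glue a copy $N_j$ of $N$ by $\alpha=(d'_j)^{-1}$ and
$\beta=(h'_j)^{\sigma_j}$, and orient $N_j$ accordingly. This defines $M$. Its
group is generated by the groups of the pieces, together with one stable letter
for each edge outside a chosen maximal tree.

Define $\rho$ to be $\rho_N$ on each $N_j$ and trivial on the stable letters,
and put
$$
\rho(h_i)=\zeta,\quad\rho(d_e)=\zeta^{\epsilon_e},\quad
\rho(h'_j)=\zeta^{2\sigma_j},\quad\rho(c_e)=\zeta^{2\sigma_j\epsilon_e}.
$$
The relation at $j$ holds because $\ell_j$ is allowed. The relation at $i$
holds because $\sum_j\sigma_ja_{ij}=0$.

Let $R'\subset R(\pi_1(M))$ be the subfunctor defined by $r(h_1)\in T(A)$. By
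Lemma \ref{tor}.1, $R(\pi_1(M))$ is the product of $R'$ with a smooth germ. Let
$r\in R'(A)$. All $\rho(h_i)$ and $\rho(h'_j)$ have order three. Applying Lemma
\ref{tor}.2 successively along the maximal tree, we see that $r$ maps the
groups of all the product pieces into $T(A)$. By the same lemma, it maps the
stable letters into $T(A)$.

Write $r(h_i)=\zeta e^{x_i}$. The relation at $j$ says that $r|_{\pi_1(N_j)}$
is a point of $R'_N$ with $w=\ell_j(x)$. Lemma \ref{block} then determines
$r(h'_j)$, and hence $r(c_e)$. The relation at $i$ becomes
$$
0=\sum_j\sigma_ja_{ij}\Psi'(\ell_j(x))=\frac{\partial\Phi}{\partial x_i}(x),
$$
and there are no other conditions. Thus a point of $R'$ consists of a point $x$
of $\Crit(\Phi)$, a point of $R'_N$ above each $\ell_j(x)$, and arbitrary lifts
in $T(A)$ of the stable letters. By Lemma \ref{block}, $R'$ is smooth over
$\Crit(\Phi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
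We may assume $f(0)=0$. We first reduce to the case $\deg f\le3$. Suppose
$f=f_0+x_ix_jP$, where $P$ is a term of degree at least two. Introduce two new
variables, and replace $f$ by
$$
f_0+zP+y(z-x_ix_j)=f+(y+P)(z-x_ix_j).
$$
Since $y+P$ and $z-x_ix_j$ can be taken as new coordinates, this does not
change $\Crit(f)$. It lowers the degree of the chosen term, and adds only terms
of degrees two and three. After finitely many such steps we have $f=f_2+f_3$,
with $f_l$ homogeneous of degree $l$ and with rational coefficients.

An isolated critical point is finitely determined \cite[I.2]{GLS}. That is,
there is $d\geq3$ such that every power series agreeing with $f$ up to degree
$d$ is obtained from $f$ by a formal change of coordinates.

Let $S_l$ be the space of forms of degree $l$ over $\Q$. The vectors
$(\ell,\ell^2,\ldots,\ell^d)$, for allowed $\ell$, span
$S_1\oplus\cdots\oplus S_d$. Indeed, a linear functional vanishing on all of
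them gives a polynomial in the coefficients of $\ell$ which vanishes on a
Zariski dense set. Each homogeneous part of this polynomial is then zero, and
the $l$-th powers of linear forms span $S_l$.

Clearing denominators and repeating forms, we find allowed forms $\ell_j$,
signs $\sigma_j$ and a positive integer $D$ such that
$$
\sum_j\sigma_j\ell_j^2=2Df_2,\qquad\sum_j\sigma_j\ell_j^3=3Df_3,\qquad
\sum_j\sigma_j\ell_j^l=0\quad(l=1,\ 4\le l\le d).
$$
The series $\Phi$ of Lemma \ref{graph} then agrees up to degree $d$ with
$$
D(f_2+cf_3)=Dc^{-2}f(cx).
$$
Hence $\Crit(\Phi)\cong\Crit(f)$. Lemma \ref{graph} and Theorem \ref{main1}
complete the proof.
\end{proof}

The case $f=x^{k+1}$ gives the following.

\begin{cor}
For every $k\geq2$, there is a Calabi--Yau threefold whose Kuranishi space is
stably isomorphic to $\Spec\C[x]/(x^k)$. In particular, this Kuranishi space is
nowhere reduced, and its minimal defining equation has order $k$.
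\end{cor}

\begin{rem}
We do not claim that every singularity defined over $\Q$ occurs, as it does in
the moduli spaces studied in \cite{Vak}. However, Theorem \ref{main1} also
gives reduced singularities, which are not covered by Theorem \ref{main2}.
\end{rem}

\begin{exa}\label{torus}
Let $M$ be the three-torus and $\rho$ the trivial representation. The
exponential map identifies $R(\Z^3,\rho)$ with the germ at zero of the scheme
of commuting triples in $\g$. In a suitable basis, the bracket of $\g$ is the
vector product. So this scheme is defined by the $2\times2$ minors of a generic
$3\times3$ matrix. Hence there is a Calabi--Yau threefold whose Kuranishi space
is stably isomorphic to the vertex of the cone over the Segre variety
$\mathbf P^2\times\mathbf P^2\subset\mathbf P^8$. This germ is normal, and is
not a complete intersection.
\end{exa}

\end{document}
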